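\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Landau's Constant for Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that holomorphic functions in the unit disc which omit a lattice obey the covering estimate conjectured by Rademacher for Landau's constant, and that the hexagonal lattice is the only extremal one. Previously this was known only near the hexagonal lattice. The proof uses the Fourier series of a product of two solutions of Lam\'e's equation, together with twists along closed geodesics.
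\end{abstract}

\maketitle

\noindent{\footnotesize {\bf 2020 AMS Classification Numbers}: Primary 30C25; Secondary 30F45, 33E10, 11H31.}

\section{Motivation and outline of the method}

We study how small the hyperbolic metric can be in the complement of a plane lattice. Two quantities are compared.

\begin{dfn}
For a lattice $\Lambda\subset\mathbb C$, let $\rho(z)|\dd z|$ be the complete conformal metric of curvature $-1$ on $\mathbb C\setminus\Lambda$, and let $R$ be the covering radius, that is, the radius of the largest disc in $\mathbb C\setminus\Lambda$.
\end{dfn}

\textit{Landau's constant} $L$ (\cite{landau}) is the largest number such that the image of any holomorphic $f$ on the unit disc, with $|f'(0)|=1$, contains discs of every radius less than $L$. Ahlfors (\cite{ahlfors}) proved $L\ge\frac12$; see \cite{yana} for a strict improvement. Rademacher (\cite{rad}) took for $f$ the universal covering of the complement of the hexagonal lattice, with $f(0)$ the centre of a triangle, and obtained
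\[
L\le L_0:=\frac{\Gamma(1/3)\Gamma(5/6)}{\Gamma(1/6)}=0.5432589\ldots.
\]
He conjectured that $L=L_0$. A universal covering has $|f'(0)|=2/\rho(f(0))$, so his computation says that $R\rho=2L_0$ at the centre of the triangle.

The natural competitors are the other lattices. Baernstein and Vinson (\cite{bv}) showed that among them the hexagonal lattice gives a strict \textit{local} extremum. Rectangular lattices are treated in \cite{befs} and \cite{erem}, and an analogous problem for Gaussian lattice sums is solved in \cite{bfs}. The difficulty in the global problem is that $\rho$ depends on an accessory parameter with no known closed form (\cite{krv}), and that its minimum point moves with the lattice. Here we settle the global problem.

\begin{thm}\label{main}
For every lattice $\Lambda$ and every $z\notin\Lambda$,
\[
R\,\rho(z)\ge 2L_0 .
\]
Equality holds if and only if $\Lambda$ is hexagonal and $z$ is the centre of one of its fundamental equilateral triangles. Hence a holomorphic function on the unit disc which omits $\Lambda$ satisfies $L_0|f'(0)|\le R$.
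\end{thm}

An approximation to $\rho$ cannot by itself give a sharp inequality. We therefore use the exact first order conditions at an extremal lattice, and arrange for the errors in them to vanish when the fundamental triangle is isosceles. (Reduction to isosceles triangles is also a step in Montgomery's theorem on theta functions, \cite{mont}.) The proof combines the following:

\begin{enumerate}
\item Express $\rho$ through a product of two solutions of Lam\'e's equation (Section \ref{strip}).
\item Estimate the Fourier coefficients of the product from a recurrence (Section \ref{fourier}).
\item Find the length of a closed geodesic by an area argument (Section \ref{geod}).
\item Discard thin lattices (Section \ref{thin}).
\item Twist along the geodesic (Section \ref{twist}).
\item Apply the resulting equations to two sides of the triangle in turn (Sections \ref{short} and \ref{long}).
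\end{enumerate}

We write $O^*(x)$ for a quantity of modulus at most $x$, and $x_\pm=\max(\pm x,0)$. All numerical bounds can be checked with a calculator.

\section{The metric in a strip}\label{strip}

Every lattice has a fundamental triangle with no obtuse angle, and $R$ is its circumradius. Choose one side. After a similarity, the ends of this side are $\pm\pi i$ and the third vertex is $Y+i\chi$, with $Y>0$ and $0\le\chi\le\pi$. Calling the variable $t$, the omitted set is
\[
\pi i+2\pi i\,\mathbb Z+T\,\mathbb Z,\qquad T=Y+i(\pi+\chi).
\]
If the side is a shortest one, then $Y\ge\pi\sqrt3=5.441\ldots$. \textit{We assume throughout that $Y\ge4.97$.} With $\sigma=Y^2-\pi^2+\chi^2$,
\begin{equation}\label{R}
R=\frac{|T|\,|T-2\pi i|}{2Y}=\frac{\sqrt{\sigma^2+4\pi^2Y^2}}{2Y}\ge\frac{Y^2+\pi^2}{2Y}.
\end{equation}
We fix the notation
\begin{gather*}
q=e^{-T},\qquad \ve=|q|<0.007,\qquad j=\im q=\ve\sin\chi,\\
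A=e^{-t},\quad B=e^{t-T},\quad a=|A|,\quad b=|B|,\quad D=Y/2-\re t .
\end{gather*}
Thus $AB=q$, $a=\sqrt\ve\,e^{D}$ and $b=\sqrt\ve\,e^{-D}$. We also put $h_n=\sum_{k=0}^nA^kB^{n-k}$.

The strip $0<\re t<Y$, taken modulo $2\pi i$, is an annulus in the once punctured torus. It lifts injectively to the corresponding annular cover, which is $|\re\Phi|<\pi/(2\nu)$ modulo $2\pi i$ for some $\nu>0$. The circle $\re\Phi=0$ is a closed geodesic of length $2\pi\nu$, and comparing moduli gives $\nu\le\pi/Y$. We normalize the lift so that $\Phi(t+2\pi i)=\Phi(t)+2\pi i$ and $\Phi(T-t)=-\Phi(t)$. In the strip,
\begin{equation}\label{rho}
\frac1\rho=\frac{|P|\cos(\nu\re\Phi)}{\nu},\qquad P:=\frac1{\Phi'}=p_0+\sum_{n\ge1}p_n(A^n+B^n).
\end{equation}

The function $e^{i\nu\Phi}$ is a branch of the inverse of the universal covering by a half-plane. Its Schwarzian derivative is elliptic, with principal part $\frac12(t-\pi i)^{-2}$ at the puncture. So it equals $\frac12(\kappa-U)$, where $\kappa$ is a constant and
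\begin{equation}\label{U}
U=\sum_{k\in\mathbb Z}\frac1{4\cosh^2\frac12(t-kT)}=\sum_{n\ge1}\frac{(-1)^{n-1}n}{1-q^n}(A^n+B^n).
\end{equation}
Hence $y_\pm=P^{1/2}e^{\pm i\nu\Phi/2}$ solve Lam\'e's equation $4y''=(U-\kappa)y$, and their product satisfies
\begin{equation}\label{third}
P'''=(U-\kappa)P'+\tfrac12U'P .
\end{equation}
Both exponents of Lam\'e's equation at a puncture are $\frac12$, so $P$ is bounded in the strip. The numbers $\nu$ and $\kappa$ depend continuously on $T$ (\cite{ab}).

\section{Fourier coefficients}\label{fourier}

In Lemmas \ref{coef}--\ref{length} we suppose that $\nu\le0.33$; Proposition \ref{nu} will show that this always holds. Define $\gamma_n=(-1)^{n-1}x_n^0$ by
\begin{equation}\label{rec0}
2n\Bigl(1+\frac{\nu^2}{n^2}\Bigr)x^0_n=1-\sum_{1\le k<n}\Bigl(1-\frac{k^2}{n^2}\Bigr)x^0_k .
\end{equation}
The first three values are
\begin{gather*}
\gamma_1=\frac1{2(1+\nu^2)}\in[0.4508,0.5],\qquad
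-\gamma_2=\frac{4-3\gamma_1}{4(4+\nu^2)}\in[0.156,0.1612],\\
\gamma_3=\frac{9-8\gamma_1+5\gamma_2}{6(9+\nu^2)}\in[0.078,0.084].
\end{gather*}
For $n\ge4$, the right side of (\ref{rec0}) truncated at $k=3$ lies in $(0,0.43)$, and induction gives $|\gamma_n|\le0.054$.

\begin{lem}\label{coef}
We have $\kappa=\nu^2+O^*(0.6\ve)$ and, for $n\ge1$,
\begin{align*}
p_0&=1+2\gamma_1^2q+O^*(0.1\ve), & |\im p_0|&\le0.6j,\\
p_n&=\gamma_n+O^*(0.5\ve), & |\im p_n|&\le0.5j.
\end{align*}
\end{lem}

\begin{proof}
We keep $\nu$ fixed and real, and let $q$ vary over the larger disc $\ve\le0.017$.

Put $s=t-T/2$ and $U=\sum_{n\ne0}U_ne^{ns}$. Then $\sum|U_n|\le0.351$ and $|U_n|\le1.018\sqrt\ve$. Lam\'e's equation has the solution $y=e^{i\nu s/2}\sum f_ne^{ns}$ when
\begin{equation}\label{hill}
\bigl(4n(n+i\nu)+\Delta\bigr)f_n=\sum_kU_{n-k}f_k,\qquad\Delta=\kappa-\nu^2.
\end{equation}
This is an eigenvalue problem for a perturbation, of norm at most $0.351$, of a diagonal operator. For any real $\nu$, exactly one eigenvalue has $|\Delta|<3.6$. It is simple, it satisfies $|\Delta|\le0.351$, and it is holomorphic in $\sqrt q$.

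The hyperbolic metric corresponds to this eigenvalue. Indeed $P^{1/2}$ is periodic, as $\Phi$ is injective on the annulus, so $y_+$ has the above form. Kraus' inequality bounds the Schwarzian of a univalent function at the centre of a disc of radius $r$ by $6/r^2$ (\cite{lehto}). Applied to $e^{i\nu\Phi}$, it gives $\Delta\to0$ as $Y\to\infty$, and the claim follows by continuity in $T$.

By (\ref{hill}) we may take $f_0=1$, and then $\sum_{n\ne0}|f_n|\le0.107$. The equation $\Delta=\sum U_{-n}f_n$ gives $|\Delta|\le0.015$. Substitute (\ref{hill}) into this sum. The terms with $n=\pm1$, $k=0$ give $\gamma_1q+O^*(0.02\ve)$; the other terms with $n=\pm1$ give $O^*(0.06\ve)$; and those with $|n|\ge2$ give $O^*(0.02\ve)$. So
\[
\Delta=\gamma_1q+O^*(0.1\ve).
\]

For each $q$ let $P$ be a multiple of $y(s)y(-s)$, and write $P=p_0(1+F)$ with $F=\sum_{n\ge1}(-1)^{n-1}x_n(A^n+B^n)$. Equation (\ref{third}) becomes
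\[
2n\Bigl(1+\frac{\kappa}{n^2}\Bigr)x_n=\frac1{1-q^n}-\sum_{k\ge1,\,k\ne n}\Bigl(1-\frac{k^2}{n^2}\Bigr)x_k\Bigl(\frac1{1-q^{n-k}}+\frac{q^k}{1-q^{n+k}}\Bigr).
\]
Write the right side as $1-\sum_{k<n}(1-k^2/n^2)x_k+e_n$, and subtract (\ref{rec0}):
\begin{equation}\label{diff}
2n\Bigl(1+\frac{\kappa}{n^2}\Bigr)(x_n-x_n^0)=e_n-\frac{2\Delta}nx_n^0-\sum_{k<n}\Bigl(1-\frac{k^2}{n^2}\Bigr)(x_k-x_k^0).
\end{equation}
Since $P$ is bounded, $\delta=\sup|x_n-x_n^0|$ is finite. Termwise estimates give
\[
|e_1-(1+3\gamma_2)q|\le(0.035+3.3\delta)\ve,\qquad|e_n|\le(0.9+4\delta)\ve\quad(n\ge2),
\]
and we note that $|1+3\gamma_2-2\gamma_1^2|\le0.111$. Now (\ref{diff}) yields $\delta\le0.251\ve+0.51\delta$, so $\delta\le0.009$. Using (\ref{diff}) again, we get $|x_1-x_1^0|\le0.15\ve$ and, by induction, $|x_n-x_n^0|\le0.3\ve$.

We normalize $P$ so that $1/P$ has mean $1$ on $\re s=0$, as $\Phi'$ does. Then $p_0$ is the mean of $1+F^2-F^3/(1+F)$. On this line $|F|\le0.138$, and $|F|^2$ has mean at most $0.51\ve$. This gives the formula for $p_0$, and hence that for $p_n$.

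Finally, the $p_n$ are unchanged by $\sqrt q\mapsto-\sqrt q$. They are therefore holomorphic in $q$, and they are real for real $q$. By Dieudonn\'e's lemma (\cite{dieu}), a holomorphic self-map of the unit disc fixing $0$ has derivative at most $1$ in modulus for $|z|\le\sqrt2-1$. As $0.007<0.017(\sqrt2-1)$, integration from $\bar q$ to $q$ gives the bounds on the imaginary parts.
\end{proof}

We shall use the following consequences without comment:
\begin{gather*}
\re p_1\ge0.4473,\quad |p_1|\le0.5035,\quad \re p_2\le-0.152,\quad|p_2|\le0.165,\\
\re p_3\ge0.074,\quad|p_3|\le0.088,\quad|p_n|\le0.058\quad(n\ge4).
\end{gather*}

\begin{lem}\label{Q}
If $a,b\le0.27$, then $\Phi=t-T/2+(A-B)Q$, where
\[
Q=\gamma_1+O^*\bigl(0.01+0.33(a+b)\bigr).
\]
\end{lem}

\begin{proof}
Let $1/P=1+\sum r_n(A^n+B^n)$, so that $Q=-\sum r_nh_{n-1}/n$. On the line $a=0.27$, the moduli of the Fourier coefficients of $P-1$ sum to at most $0.1676$. From $1/P=1-(P-1)+(P-1)^2/P$ we get $\sum|r_n+p_n|\,0.27^n\le0.0338$. Thus $|r_1|\le0.63$ and $\sum_{n\ge2}|r_n|\,0.27^{n-2}\le0.66$. The coefficient of $A$ in $P\cdot(1/P)$ vanishes:
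\[
p_0r_1+p_1+\sum_{n\ge1}q^n(p_{n+1}r_n+p_nr_{n+1})=0 .
\]
Hence $|r_1+\gamma_1|\le0.01$. It remains to use $|h_{n-1}|\le\frac n2(a+b)\,0.27^{n-2}$ for $n\ge2$.
\end{proof}

\section{The closed geodesic}\label{geod}

To relate $\nu$ to $Y$, we compare the lattice with a single row of punctures. Let
\[
\vartheta(\nu)=\arg\frac{\Gamma(1+i\nu)}{\Gamma(\frac12+i\nu)}=\sum_{k\ge1}(-1)^{k-1}\arctan\frac{2\nu}k,\qquad
Y_1(\nu)=\frac{\pi-4\vartheta(\nu)}\nu .
\]
The differentiated series alternate, and show that $\vartheta$ is increasing and concave on $[0,\frac12]$. In particular $Y_1$ is decreasing on $(0,0.33]$.

\begin{lem}\label{length}
$|Y-Y_1(\nu)|\le2.4\,\ve$.
\end{lem}

\begin{proof}
By Lemma \ref{Q}, $\re\Phi$ has opposite signs on the lines $D=\pm0.1$, so the geodesic lies between them. There $|P-1|^2\le1.2\ve$, by Lemma \ref{coef}.

Cut the torus along the geodesic, and view the resulting surface $\Sigma$ as the part of $\mathbb C/2\pi i\mathbb Z$ between the geodesic and its translate by $-T$. Attach the half-cylinder $\re\Phi\ge0$ along the first boundary curve, and attach a second one symmetrically along the other. We get a new cylinder $\mathbb C/2\pi i\mathbb Z$. We choose its coordinate $t_1$ so that $t\mapsto-t$ becomes $t_1\mapsto-t_1$, the point $t=0$ is $t_1=0$, and the puncture is $t_1=\pi i$. On the first boundary curve,
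\[
t=\frac T2+\Phi+\sum_{n\ge1}\alpha_n(e^{n\Phi}-e^{-n\Phi}),\qquad
t_1=\frac{T_1}2+\Phi-\sum_{n\ge1}\beta_ne^{-n\Phi}.
\]
The function $t-t_1$ is odd and holomorphic on $\Sigma$, with the puncture filled in. Its Dirichlet integral is $2\pi\sum n(|\alpha_n|^2-|\beta_n-\alpha_n|^2)\ge0$, so $\sum n|\beta_n|^2\le4\sum n|\alpha_n|^2$. The integrals of $(t-t_1)\,\dd t_1$ over the two boundary curves are equal by symmetry, and their sum is zero. This gives $T-T_1=-2\sum n\alpha_n\beta_n$. Since $\dd t/\dd\Phi=P$, Parseval's formula yields
\[
|T-T_1|\le4\sum n^2|\alpha_n|^2\le2\max|P-1|^2\le2.4\,\ve .
\]

It remains to show that $\re T_1=Y_1(\nu)$. The Schwarzian of $e^{i\nu\Phi}$ with respect to $t_1$ is even and periodic, has the usual double pole, and tends to $\nu^2/2$ at both ends. So it is $\frac12\nu^2-\frac18\cosh^{-2}(t_1/2)$, and the corresponding linear equation is Legendre's. The solution asymptotic to $e^{i\nu t_1/2}$ at $+\infty$ is
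\[
\phi(t_1)=\Gamma(1-i\nu)\,\mathsf P^{i\nu}_{-1/2}\bigl(\tanh(t_1/2)\bigr).
\]
By continuation of (\ref{rho}), the reciprocal of the density in this coordinate is $\nu^{-1}\re(e^{-i\nu\re T_1/2}\phi^2)$ for real $t_1$ near $0$. It is even, so its derivative vanishes at $0$. By the values of the Ferrers function and its derivative at $0$ (\cite[14.5.1--2]{dlmf}) and the duplication formula, $\phi(0)\phi'(0)$ is a nonzero real multiple of $\Gamma(1-i\nu)^2/\Gamma(\frac12-i\nu)^2$. Therefore $\nu\re T_1+4\vartheta(\nu)$ is an odd multiple of $\pi$. As $\nu Y\le\pi$, it lies in $(0,3\pi)$, so it equals $\pi$.
\end{proof}

\begin{prop}\label{nu}
For all $Y\ge4.97$,
\[
\frac{2.8464}{Y+3.88}\le\nu<0.33,\qquad \nu R\ge1.1011-1.2\,\nu\ve .
\]
If $Y\ge\pi\sqrt3$, then $\nu\le\bar\nu:=\pi/(Y+4.8)$. If $Y\ge6.4$, then $\nu^2\le0.0772$.
\end{prop}

\begin{proof}
To five places, $\vartheta(0.28)=0.34412$, $\vartheta'(0.28)=0.96552$, $\vartheta(0.307)=0.36939$ and $\vartheta(0.33)=0.38964$. Since $Y_1(0.33)<4.8$, Lemma \ref{length} excludes $\nu=0.33$. As $\nu$ is continuous and is small for large $Y$, we always have $\nu<0.33$.

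In the same way, $\nu<0.307$ for $Y\ge\pi\sqrt3$ and $\nu<0.28$ for $Y\ge6.4$. The last two claims follow from $\pi/\nu=Y_1+4\vartheta/\nu$, since $\vartheta/\nu$ decreases.

The tangent to $\vartheta$ at $0.28$ gives $\ell:=\nu Y_1\ge2.8464-3.863\nu$, and hence the lower bound for $\nu$. By (\ref{R}), $\nu R+1.2\nu\ve\ge(\ell^2+\pi^2\nu^2)/(2\ell)$, which increases with $\ell$ for $\ell\ge\pi\nu$. Replacing $\ell$ by its lower bound and minimizing over $\nu$, we get
\[
\frac{2.8464\,\pi}{\pi+\sqrt{3.863^2+\pi^2}}>1.1011 .\qedhere
\]
\end{proof}

\section{Thin lattices}\label{thin}

By periodicity and evenness, we may always place a minimum point of $\rho$ in $0\le\re t\le Y/2$, so that $b\le a\le1$ and $D\ge0$.

\begin{prop}\label{low}
Suppose that $t$ minimizes $\rho$, that $R\rho(t)\le2L_0$, and that the chosen side is a shortest one. Then $a<0.39$ and $Y<11$. If also $\chi=0$ and $A>0$, then $Y<6.4$.
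\end{prop}

\begin{proof}
With $u=\log\rho$, the Schwarzian is $2(u_{tt}-u_t^2)$. At a minimum, $u_t=0$ and $|u_{tt}|\le u_{t\bar t}=\rho^2/4$. Hence
\begin{equation}\label{hess}
|U-\kappa|\le\rho^2 .
\end{equation}
The term $k=0$ in (\ref{U}) is $A/(1+A)^2$. If $b\le0.012$, it follows that
\begin{equation}\label{hess2}
\frac a{(1+a)^2}\le\nu^2+\rho^2+0.6\ve+1.03\,\ve\Bigl(a+\frac1a\Bigr).
\end{equation}
Here $\ve\le0.004334$, $\nu^2\le0.0941$ and $\rho^2\le4L_0^2/R^2\le0.0898$. For $a\ge0.39$ the left side exceeds $0.201$ and the right side is less than $0.2$. So $a<0.39$.

Now let $Y\ge6.4$ and $N=\nu^2(1+\nu^2)$. The lower bound for $\nu$ gives $2\sqrt\ve\le N$: check this at $Y=6.4$ and compare logarithmic derivatives. Proposition \ref{nu} and (\ref{rho}) give
\begin{equation}\label{value}
\log|P|+\log\cos(\nu\re\Phi)=\log\frac\nu\rho\ge\log\frac{\nu R}{2L_0}\ge0.0133-0.31\ve .
\end{equation}
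In particular $\rho<\nu$. If $a\ge3.45\nu^2$, then (\ref{hess2}) would give $2.15\nu^2\le2.13\nu^2$. So $a<3.45\nu^2<0.267$.

Write $a-b=N\sinh x$. Then $0\le x\le2$, $D\ge x$ and $a+b\le N\cosh x$. By Lemma \ref{Q},
\begin{multline*}
\gamma_1(a-b)+\log\cos(\nu\re\Phi)\\
\le\frac{\nu^2}2\Bigl(\sinh x-\bigl(x-0.04\cosh x-0.0025\cosh^2x\bigr)_+^2\Bigr)\le0.172\,\nu^2 .
\end{multline*}
(The bracket rises to $0.3415$ near $x=0.71$, falls, and rises again to $0.3358$ at $x=2$.)

If $\chi=0$ and $A>0$, then $q=-\ve$ and $B=-b$. In this case $p_0\le1-0.33\ve$, and the terms of $P$ with $n\ge2$ sum to at most $-0.12(a^2+b^2)\le-0.24\ve$. So $\log|P|\le\gamma_1(a-b)-0.4\ve$. Since $0.172\cdot0.0772<0.0133$, this contradicts (\ref{value}).

If $Y\ge11$ and $\chi$ is arbitrary, then $\nu^2\le0.0396$, $a\le0.137$, and
\[
\log|P|-\gamma_1(a-b)\le b+0.18(a^2+b^2)+\ve\le0.0042,
\]
where we used $ab=\ve$. This also contradicts (\ref{value}).
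\end{proof}

The lattices with $Y\le11$ form a compact family. Hence $R\rho(z)$ attains its infimum over all pairs $(\Lambda,z)$, and the infimum is at most $2L_0$. \textit{From now on we fix such an extremal pair.}

\section{Twisting}\label{twist}

In this section the chosen side need not be a shortest one. Put
\begin{gather*}
G(x)=\sum_{n\ge1}np_nx^n,\qquad H=\sum_{n\ge1}\frac{np_nq^n}{1-q^n}(A^n+B^n),\\
m=\frac\sigma4+\frac{\pi^2Y^2}\sigma,\qquad J=\frac\chi{2m},
\end{gather*}
and note that $j\le2m\ve J$.

\begin{prop}\label{stat}
At an extremal pair with $b\le a<1$,
\begin{gather}
G(B)-G(A)=P'=\nu\tan(\nu\re\Phi),\label{crit}\\
\im G(A)=\im G(B)=J\re p_0-\im H+O^*(0.068j).\label{tw}
\end{gather}
\end{prop}

\begin{proof}
Differentiating (\ref{rho}) gives (\ref{crit}), and so the first equality in (\ref{tw}).

For the second we use a Fenchel--Nielsen twist (see \cite{wolpert}). Cut the torus along a level curve of $\re\Phi$ lying in the strip to the right of our point, and reglue after the shift $\Phi\mapsto\Phi-i\theta$, with $\theta$ real. The shift is an isometry, so the old metric is the hyperbolic metric of the new punctured torus. The new flat coordinate, normalized to keep the period $2\pi i$, is $t+\theta v(t)+O(\theta^2)$ by \cite{ab}. Let its other period be $T+\theta\dot T+O(\theta^2)$. The gluing requires
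\[
v(t)-v(t-T)=\dot T-iP(t),
\]
which determines $\dot T$ and $v'$ uniquely. Comparing Fourier coefficients, $\dot T=ip_0$ and $v'=-i(G(B)+H)$. So $\log\rho$ changes at the rate $-\re v'=-\im(G(B)+H)$.

The logarithm of the circumradius (\ref{R}) changes at the rate
\[
\re\Bigl(ip_0\Bigl(\frac1T+\frac1{T-2\pi i}-\frac1Y\Bigr)\Bigr)=J\re p_0-\mu\im p_0,
\]
where
\[
0<\mu=\frac{\sigma(2Y^2-\sigma)}{Y(\sigma^2+4\pi^2Y^2)}\le\frac{Y^2+\pi^2}{4\pi Y^2}<0.112 .
\]
The circumradius is at least the covering radius even if the triangle becomes obtuse. Its product with $\rho$ is therefore minimal at $\theta=0$, and the two rates add up to zero.
\end{proof}

Write $\xi=\im A$ and $\eta=\im B$. From $\im(AB)=j$, in the form $a^2\eta=\im(q\bar A)$, we have
\begin{equation}\label{prod}
a|\eta|\le j+b|\xi| .
\end{equation}
For $b\le a\le0.39$, Lemma \ref{coef} gives
\begin{equation}\label{H}
|\im H|\le0.52(a+b)j+0.004(|\xi|+|\eta|).
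\end{equation}
Let $G_0$ be $G$ with each $p_n$ replaced by $\re p_n$. For $|x|\le a$, completing the square in $\re x$ gives
\[
\re G_0'(x)\ge0.4473-\frac{0.66^2}{72\re p_3}-9a^2\re p_3-0.058\sum_{n\ge4}n^2a^{n-1}\ge M_-,
\]
where $M_-=0.269$ if $a\le0.29$, and $M_-=0.13$ if $0.29<a\le0.39$. Integrating along a vertical segment,
\begin{equation}\label{GA}
\im G(A)=M\xi+O^*\Bigl(\frac{aj}{2(1-a)^2}\Bigr)\quad\text{for some }M\ge M_- .
\end{equation}
If $b\le0.033$, then likewise $|\im G(B)|\le M_+|\eta|+0.02j$, with $M_+=\gamma_1+0.027$. In that case (\ref{tw}) gives
\begin{align}
M_-|\xi|&\le M_+|\eta|+\Bigl(0.02+\frac a{2(1-a)^2}\Bigr)j,\label{one}\\
0.995J&\le(M_++0.004)|\eta|+0.004|\xi|+(0.11+0.52a)j.\label{two}
\end{align}

\section{The shortest side}\label{short}

\begin{prop}\label{iso}
If the chosen side is a shortest one, then $\chi=0$ and $A>0$. That is, the triangle is isosceles on this side, and the extremal point lies on its axis.
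\end{prop}

The proof occupies this section. We know that $\pi\sqrt3\le Y<11$, $\ve\le0.004334$, $\gamma_1\ge0.4569$ and $a<0.39$. As $m$ is convex in $\sigma\in[Y^2-\pi^2,Y^2]$,
\[
m\le\bar m:=\frac{Y^2+3\pi^2}4+\max\Bigl(\frac{\pi^4}{Y^2-\pi^2},\frac{\pi^2}4\Bigr),\qquad\bar m\ve\le0.0856 .
\]

\subsection{Far from the middle of the strip}

Suppose $a\ge0.16$, so that $b\le0.0271$. Since $J\ge5.84j$, (\ref{one}) and (\ref{two}) give $j\le0.1|\eta|$. They then give $|\xi|\le2.1|\eta|$ if $a\le0.29$, and $|\xi|\le4.5|\eta|$ otherwise. In both cases (\ref{prod}) forces $\eta=0$. So $j=\xi=J=0$, which means that $\chi=0$ and $A$ is real. If $A$ were negative, then $U<-0.18$, contrary to (\ref{hess}).

\subsection{Near the middle of the strip}

Suppose now that $a<0.16$, so that $a+b<0.188$. Put $C=A+B$, $S=\re C$, and
\[
W=\sum_{n\ge1}np_nh_{n-1}=p_1+2p_2C+3p_3(C^2-q)+\cdots=we^{-i\psi},
\]
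where $w=|W|$. Thus $P'=-(A-B)W$.

The $h_n$ are real polynomials in $C$ and $q$, generated by $(1-Cx+qx^2)^{-1}$. For $|C|\le0.19$ and $|q|\le0.004334$, this series is majorized by $(1-0.211x)^{-1}$. So
\[
|h_n|\le0.211^n,\quad|\partial_Ch_n|\le n\,0.211^{n-1},\quad|\partial_qh_n|\le(n-1)\,0.211^{n-2}
\]
for $n\ge1$. Using these bounds for the terms of $W$ with $n\ge4$, we find
\begin{equation}\label{W}
\re W\ge0.44-0.33S_+\ge0.377,\qquad\im W=-c\im C+O^*(1.23j),
\end{equation}
where $0<c\le0.377-0.44S_++0.53S_-$. Also $w\le0.579$. It follows that
\[
|\tan\psi|\le1.27|\im C|+3.3j\le0.256 .
\]

Define real numbers $X$, $I$, $\omega$ and $d$ by
\[
Ce^{-i\psi}=X+iI,\qquad\omega=\chi+2\psi,\qquad A-B=de^{i\psi};
\]
here $d$ is real because $P'$ is. From $I=\im C\cos\psi-S\sin\psi$ we get
\begin{equation}\label{imC}
|\im C|\le1.37|I|+0.83j .
\end{equation}
The relations $C^2-(A-B)^2=4q$ and $|C|^2+d^2=2(a^2+b^2)$, together with $\re(C\,\overline{(A-B)})=a^2-b^2$, give
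\begin{equation}\label{ids}
XI=2\ve\sin\omega,\quad Xd=2\ve\sinh2D,\quad X^2=4\ve\Bigl(\sinh^2D+\sin^2\frac\omega2\Bigr).
\end{equation}
Moreover $I^2\le|X+d+iI|\,|X-d+iI|=4\ve$, so $|I|\le0.132$.

We now rewrite the two equations of Proposition \ref{stat}. By Lemma \ref{Q}, equation (\ref{crit}) reads
\begin{equation}\label{D}
D=\frac1\nu\arctan\frac{wd}\nu+d\re(e^{i\psi}Q),\qquad\text{where}\quad\re(e^{i\psi}Q)\ge0.37 .
\end{equation}
In particular $d\ge0$. Next, $Ch_{n-1}=A^n+B^n+2qh_{n-2}$ (with $h_{-1}=0$) and $wI=\im(CW)$. So (\ref{tw}) reads
\[
\tfrac12wI=J\re p_0-\im(qZ)+O^*(0.068j),
\]
where
\[
Z=\frac Hq-\sum_{n\ge2}np_nh_{n-2}=-2p_2+\Bigl(\frac{p_1}{1-q}-3p_3\Bigr)C+\cdots.
\]
The same majorants give $|Z|\le0.4$ and $|\im Z|\le0.44|\im C|+2.1j$. With (\ref{imC}) we obtain
\begin{equation}\label{I}
\tfrac12wI=J\re p_0+O^*(0.48j+0.003|I|).
\end{equation}

If $\chi=0$, then (\ref{I}) gives $I=0$, and so $\im C=\psi=0$. Thus $A$ and $B$ are real, with $A\ge B$ and $AB<0$. Hence $A>0$, as required.

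\subsection{Excluding $\chi>0$}

Suppose $\chi>0$. We bound $\omega/I$ from both sides. By (\ref{I}) and $j\le2m\ve J$, we have $I>0$ and
\[
\chi\le\frac{1.02\,\bar mw}{1-\bar m\ve}\,I,\qquad j\le0.0955\,wI .
\]
By (\ref{W}), $(\re W-cS)\sin\psi\le(c+0.118\re W)I$. For $|S|\le0.19$, the stated bounds on $c$ and $\re W$ turn this into $\sin\psi\le1.06I$. So $\psi\le1.07I$, and
\begin{equation}\label{upper}
\frac\omega I\le\frac{1.02\,\bar mw}{1-\bar m\ve}+2.14 .
\end{equation}

In the other direction, we claim that
\begin{equation}\label{K}
X\ge2\ve K\,\frac{\sinh2D}{2D},\qquad K=\frac{2\alpha w}{\bar\nu^2}+0.74,\quad\alpha=1-\frac{w^2d^2}{3\bar\nu^2}.
\end{equation}
If $d>0$, then (\ref{D}) gives $2D\ge Kd$, and (\ref{K}) follows from (\ref{ids}).

If $d=0$, then $D=\re\Phi=P'=0$ and $P''=CW\ne0$. In terms of the increment $\zeta$ of $\Phi$, the quadratic part of $-\log\rho$ is $\frac12\re(PP''\zeta^2)-\frac12\nu^2(\re\zeta)^2$. It is nonpositive, so $|PP''-\nu^2/2|\le\nu^2/2$, that is, $\re(1/(PP''))\ge\nu^{-2}$. Approach the point along the curve on which $P'$ is real. On this curve $d$ is real, (\ref{ids}) holds, and $\re\Phi/P'\to\re(1/(PP''))$. Hence $X/(4\ve)=\lim D/d\ge w/\nu^2+0.37$, which proves (\ref{K}) in this case too.

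As $X$ and $I$ are positive, $0<\omega<\pi$. Combining (\ref{K}) with the first and last identities in (\ref{ids}),
\begin{equation}\label{lower}
\frac\omega I\ge K\,\frac{\sinh2D}{2D}\,\frac\omega{\sin\omega}\ge K\Bigl(1+\frac{4D^2+\omega^2}6\Bigr),\qquad4D^2+\omega^2\ge4\ve K^2 .
\end{equation}

We use these inequalities first to improve the bounds on $w$ and $\alpha$. We have $wd=|G(A)-G(B)|\le0.105$. For $Y\le6$ we have $\bar m\bar\nu^2\le1.858$ and $\alpha\ge0.956$; for $6\le Y\le11$ we have $\bar m\bar\nu^2\le1.704$, $\bar m\ve\le0.05$ and $\alpha\ge0.907$. In both ranges, since $w\ge0.377$, the right side of (\ref{upper}) is at most $1.25K$. So $4D^2+\omega^2\le1.5$. Then $X\le0.086$ by (\ref{ids}), whence $S\le0.12$; and $d^2\le4\ve\cosh^2D\le5.7\ve$. Therefore
\[
w\ge0.4,\qquad\alpha\ge0.97 .
\]

Replace $\alpha$ by $0.97$ in $K$. The right side of (\ref{upper}) divided by $K$ decreases with $w$, while $K$ increases. So we may also replace $w$ by $0.4$. With $K_0=0.0786(Y+4.8)^2+0.74$, inequalities (\ref{upper}) and (\ref{lower}) imply
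\begin{equation}\label{last}
E(Y)+\ve\bigl(\tfrac23K_0^3-0.447\,\bar m^2\bigr)\le0,\qquad E(Y)=K_0-0.408\,\bar m-2.14 .
\end{equation}
Here $K_0\ge8.984$ and $\bar m\le2.2K_0$, so the second term is at least $308\ve\ge1.33e^{-x}$, where $x=Y-\pi\sqrt3$.

On $[\pi\sqrt3,7]$ the function $E$ is concave, with $E(\pi\sqrt3)\ge-1.21$ and $E(7)\ge0.51$. So the left side of (\ref{last}) is at least $-1.21+1.1x+1.33e^{-x}>0.09$. On $[7,11]$ we have
\[
E(Y)\ge0.0786(Y+4.8)^2-0.102Y^2-5.44,
\]
which is concave and positive at both ends. Thus (\ref{last}) is false, and Proposition \ref{iso} is proved. \qed

\section{The equal sides and conclusion}\label{long}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{low} and \ref{iso}, the extremal triangle is isosceles, and its apex angle $\varphi$ satisfies $\pi/6.4<\tan(\varphi/2)\le1/\sqrt3$. The extremal point lies on the half of the axis nearer the base.

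Suppose $\varphi<\pi/3$, and choose one of the two equal sides in Section \ref{strip}. The apex is now $-\pi i$, and
\[
Y=2\pi\sin\varphi\in(4.9707,\pi\sqrt3),\qquad\chi=2\pi\cos\varphi-\pi>0,\qquad m=2\pi^2 .
\]
The point is $t=-\pi i+\lambda(2\pi i+T)$ with $\frac14\le\lambda\le\frac12$. Hence $b\le a\le0.29$ and $0<j\le0.274J$. By Proposition \ref{nu}, $\nu\ge0.305$, so $M_+\le0.4845$.

We claim that $\xi>0$. Otherwise (\ref{GA}) gives $\im G(A)\le-0.269|\xi|+0.29j$, while (\ref{prod}) gives $|\eta|\le16j+|\xi|$. Then (\ref{tw}) and (\ref{H}) give $0.995J\le0.6j$, which is false.

Since $\arg A=\pi-\lambda(3\pi+\chi)$, the claim means that $\lambda Y<\pi\tan(\varphi/2)$. Consequently
\begin{gather*}
b/a<\exp\bigl(-2\pi\cos\varphi\tan(\varphi/2)\bigr)\le e^{-\pi/\sqrt3}<0.1631,\\
b<\exp\bigl(\pi\tan(\varphi/2)-2\pi\sin\varphi\bigr).
\end{gather*}
The last bound increases with $\chi$. It is less than $0.0303$ for $\chi\le\frac12$, and less than $0.0325$ in the whole range. So $b\sin\chi/\chi<0.0312$.

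We may now apply (\ref{one}) and (\ref{two}). They give $J\le0.538|\eta|$, so $\eta\ne0$, and $|\xi|\le1.98|\eta|$. Also $j=4\pi^2\ve J\sin\chi/\chi$. Dividing (\ref{prod}) by $a|\eta|$, we reach
\[
1\le21.3\,\frac{b\sin\chi}\chi+1.98\,\frac ba<0.99,
\]
a contradiction.

So every extremal lattice is hexagonal. Proposition \ref{iso} then applies to all three sides, and the extremal point lies on all three axes of its triangle. It is the centre, where $R\rho=2L_0$ by Rademacher's computation. The last statement of the theorem follows from the Schwarz--Pick inequality $\rho(f(0))|f'(0)|\le2$.
\end{proof}

\begin{remark}\rm
Periodicity is used in an essential way, and Theorem \ref{main} does not decide whether $L=L_0$ for arbitrary omitted sets. It shows that a counterexample to Rademacher's conjecture, if there is one, cannot come from the complement of a lattice.
\end{remark}

\end{document}
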